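# Singular minimizing cones for the thin one-phase problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the thin (fractional) one-phase functional can have singular free boundaries. For every order $s\in(0,1)$ we construct a minimizing cone with an isolated singularity in dimension 16. For $s=1/2$ we construct one in dimension 12. The proof resembles the calibration method of Alberti, Bouchitté and Dal Maso. All numerical inequalities can be checked by hand.

## 1. Introduction

Let $0<s<1$ and write $X=(\xi,t)\in\mathbb R^n\times[0,\infty)$. For a ball $B$ centred on $\{t=0\}$ and $0\le V\in H^1(B\cap\{t>0\},t^{1-2s})$, put
$$
J(V;B)=c_s\int_{B\cap\{t>0\}}t^{1-2s}|\nabla V|^2\,dX+\kappa\,\big|\{\xi:(\xi,0)\in B,\ V(\xi,0)>0\}\big|,
\qquad c_s=\frac{\Gamma(s)}{2\Gamma(1-s)} .
$$
This is the thin one-phase functional of Caffarelli, Roquejoffre and Sire [CRS], the extension form of the Alt–Caffarelli functional for $(-\Delta)^s$. The value of $\kappa>0$ is immaterial, since it can be changed by multiplying $V$ by a constant. The free boundary is the boundary of $\{V(\cdot,0)>0\}$ in $\mathbb R^n$.

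A *minimizing cone* is an $s$-homogeneous function that minimizes $J$ in every ball for its own boundary values. Let $n^*(s)\le\infty$ be the least $n$ for which some minimizing cone has a singular free boundary.

**Previous results.** By work of De Silva–Roquejoffre [DR], De Silva–Savin [DS], De Silva–Savin–Sire [DSS] and Engelstein–Kauranen–Prats–Sakellaris–Sire [EKPSS], free boundaries of minimizers are regular outside a set of dimension at most $n-n^*(s)$, and $n^*(s)\ge3$. Fernández-Real and Ros-Oton [FR] asked for the first dimension in which singular stable or minimizing cones appear. They excluded axially symmetric stable cones for $n\le5$ and conjectured that all stable cones are flat for $n\le6$. To my knowledge, no singular minimizer was known for any $s\in(0,1)$ in any dimension, so it was open whether $n^*(s)$ is finite.

For the classical Alt–Caffarelli problem, De Silva and Jerison [DJ] found a singular minimizing cone in $\mathbb R^7$, and Firester, Tsiamis and Wang [FTW] found many with bi-orthogonal symmetry. For the fractional perimeter, singular minimizing cones were obtained very recently [NP, P, S]. These results concern different functionals.

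**Theorem 1.** *Let $n=16$ and $0<s<1$, or let $n=12$ and $s=1/2$. Write $\xi=(x,y)\in\mathbb R^{n/2}\times\mathbb R^{n/2}$. There are $c\in(\frac12,\frac23)$ and a continuous $s$-homogeneous function $U\ge0$ of $(|x|,|y|,t)$ with*
$$\{U(\cdot,0)>0\}=\{|x|^2<c\,|\xi|^2\},$$
*such that in every ball $U$ is the unique minimizer of $J$ with its boundary values.*

By Fubini's theorem, a minimizer stays a minimizer when dummy variables are added. This gives the following.

**Corollary 2.** *For every $s\in(0,1)$ we have $n^*(s)\le16$, and $n^*(1/2)\le12$. For each $n\ge16$ there is a minimizer whose singular set is a linear space of dimension $n-16$. For $s=1/2$ the same holds with 12 in place of 16.*

The exact value of $n^*(s)$ is not determined here.

**Method.** In [ABD], minimality for the Mumford–Shah energy is proved by subtracting a null Lagrangian, the flux of a divergence-free field through the graph of the competitor. The bulk term is then controlled by completing a square. The crack term is controlled by a constraint on *integrals* of the field, not by a pointwise bound.

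For $s=1/2$, $J(V)$ is, up to constants, the Mumford–Shah energy of $V$ extended by zero to $\{t<0\}$. Our proof has a similar structure for all $s$. A radial null Lagrangian reduces the problem to hemispheres. There an Abel transform turns the bulk term into a square. What remains is an integral constraint, Proposition 7. Polarization reduces all competitors to those for which this argument works.

Throughout, $n=4a$ with $a\in\{3,4\}$, and $z=|x|^2/|\xi|^2$. "Invariant" means invariant under $O(2a)\times O(2a)$.

## 2. An ordinary differential equation

For $\theta=\pm s$, $k>0$ and $r\in[0,1]$ set
$$p=(1-r)(1+kr),\qquad \rho=r^\theta p^{a-1},\qquad A=a+\theta/4,$$
$$\mathcal L_{\theta,k}f=\rho^{-1}(rp\rho f')'=rpf''+\big((1+\theta)p+arp'\big)f' .$$
Consider $-\mathcal L_{\theta,k}+\theta kAr$ on $L^2(\rho\,dr)$, with the natural boundary condition $rp\rho f'\to0$ at both ends. Its weights are comparable to Jacobi weights, so its spectrum is discrete. Write the lowest eigenvalue as $\theta kM$, where $M=M(\theta,k)$. By the Rayleigh quotient, $M$ is continuous in $k$. The ground state $f=f_{\theta,k}$ solves
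$$\mathcal L_{\theta,k}f=\theta k(Ar-M)f. \tag{1}$$
The boundary condition excludes the nonzero Frobenius exponents, which are $-\theta$ at $0$ and $1-a$ at $1$. So $f$ is analytic and positive on $[0,1]$. We normalize $f(0)=1$.

Integrating (1) shows that $M/A$ is the mean of $r$ for the weight $\rho f$. In particular $0<M<A$. Put $\alpha=M/(1+\theta)$.

**Lemma 3.** *Assume $\theta=s$, or $\theta=-s$ and $k\le1$.*

1. *The function $\chi=-rf'/(\theta f)$ satisfies $0\le\chi\le\frac12$.*
2. *If $\theta=s$, then $(1+kr)^{s\alpha}f$ is nondecreasing. If $\theta=-s$, then $f/(1+s\alpha kr)$ is nonincreasing.*

*Proof.* (1) We have $rp\rho f'/\theta=k\int_0^r(Ar'-M)\rho f\,dr'$. This is nonpositive, because it vanishes at $r=1$ and the integrand passes from negative to positive. So $\chi\ge0$.

By (1),
$$p\chi'+\theta p\chi(1-\chi)/r+ap'\chi=k(M-Ar).$$
Hence, wherever $\chi=\frac12$,
$$rp\chi'=\ell(r):=kr(M-Ar)-\tfrac a2rp'-\tfrac\theta4p .$$
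The function $\ell$ is affine, with $\ell(0)=-\theta/4$ and
$$\ell(1)=k(M-A)+\tfrac a2(1+k)=a(1+k)\big(\tfrac12-\chi(1)\big).$$
Suppose $\chi(r_0)>\frac12$ for some $r_0\in(0,1)$. Since $\chi(0)=0$, we have $\ell\ge0$ somewhere in $(0,r_0)$. It follows that $\ell>0$ on $[r_0,1]$. For $\theta=s$ this is because $\ell(0)<0$. For $\theta=-s$ it is because $\ell(0)>0$ and $\ell(1)>\frac a2(1-k)\ge0$. Thus $\chi(1)<\frac12$, while $\chi$ cannot return to $\frac12$ after $r_0$. This is a contradiction.

(2) Let $\tilde f=(1+kr)^{-s\alpha}$ if $\theta=s$, and $\tilde f=1+s\alpha kr$ if $\theta=-s$. The Wronskian $Z=rp\rho(\tilde f'f-f'\tilde f)$ vanishes at both ends. It satisfies $Z'=\rho f\mathcal R$, where $\mathcal R=\mathcal L_{\theta,k}\tilde f-\theta k(Ar-M)\tilde f$.

For $\theta=s$,
$$\frac{\mathcal R}{skr\tilde f}=\alpha(a+1+s)-A-\alpha(a-1-s\alpha)\frac{k(1-r)}{1+kr}.$$
This is increasing, since $s\alpha<A/2<a-1$. Hence $Z\le0$.

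For $\theta=-s$, the quotient $\mathcal R/r$ is affine with slope $-s\alpha k^2(2a+1-s-sA)<0$. Hence $Z\ge0$. ∎

For $k\le1$ write $M_+=M(s,1/k)$, $M_-=M(-s,k)$ and $A_\pm=a\pm s/4$.

**Lemma 4.** *The function $\Delta(k)=M_+-kM_--a(1-k)$ has a zero $k_0$ at which the following bounds hold.*

* *If $a=4$: $\ \frac12<k_0<1$, $\ M_+\le\frac{4(1+s)}{3+s}$, $\ M_-\le\frac{35}{32}-\frac s3$.*
* *If $a=3$ and $s=\frac12$: $\ \frac23<k_0<\frac45$, $\ M_+\le\frac{13}{10}$, $\ M_-\le\frac58$.*

*Proof.* For $\vartheta>-1$, let $m(\vartheta,k)$ be the mean of $r$ for the weight $r^\vartheta p^{a-1}$. Multiplying a weight by a nondecreasing function does not decrease its mean. So $m$ increases in both arguments, and Lemma 3(1) gives
$$A_+m(\tfrac s2,\tfrac1k)\le M_+\le A_+m(s,\tfrac1k),\qquad A_-m(-s,k)\le M_-\le A_-m(-\tfrac s2,k). \tag{2}$$
Also $m(\vartheta,1)=\prod_{i=1}^a\frac{2i-1+\vartheta}{2i+\vartheta}$.

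*The case $a=4$.* Let $k\in[\frac12,1]$. Then
$$M_-\le\frac{16-s}4\cdot\frac{2-s}{4-s}\cdot\frac{35}{64}\le\frac{35}{32}\Big(1-\frac{5s}{16}\Big)\le\frac{35}{32}-\frac s3 .$$
With $N(b)=9b^3+63b^2+114b+40$ we have
$$\int_0^1r^{b-1}(1-r)^3(1+2r)^3dr=\frac{18N(b)}{b(b+1)\cdots(b+6)} .$$
For $b=1+s$ this gives $m(s,2)=\frac{bN(b+1)}{(b+7)N(b)}$. The bound on $M_+$ now follows from (2) and
$$16(b+7)N(b)-(b+15)(b+2)N(b+1)=-9b^5-99b^4-51b^3+1415b^2+1556b-2300 .$$
Indeed, on $[1,2]$ the right side is at least $845b^2+1556b-2300>0$.

In particular $M_+<2$, so $\Delta(\frac12)<0$. By (2), $\Delta(1)>0$.

*The case $a=3$, $s=\frac12$.* Let $k\in[\frac23,\frac45]$. The first moments of $\mathrm{Beta}(\frac32,3)$ are $\frac13,\frac5{33},\frac{35}{429}$. Those of $\mathrm{Beta}(\frac12,3)$ are $\frac17,\frac1{21},\frac5{231},\frac5{429}$. They give $m(\frac12,\frac32)<0.416$ and $m(-\frac12,\frac23)>0.178$. Also $m(\frac14,1)=\frac{91}{255}$ and $m(0,1)=\frac5{16}$. Therefore (2) yields
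$$\tfrac{11}{10}<M_+<\tfrac{13}{10},\qquad \tfrac12<M_-<1 .$$
For $\theta=-\frac12$ we have $s\alpha=M_-<1$, so $f/(1+kr)$ is nonincreasing by Lemma 3(2). Thus $M_-/A_-$ is at most the mean for the weight $r^{-1/2}(1-r)^2(1+\frac45r)^3$, which is less than $0.211$. Hence $M_-<\frac58$. These bounds give $\Delta(\frac23)<0<\Delta(\frac45)$. ∎

## 3. The cone

Fix $k_0$ as in Lemma 4, and put $c=1/(1+k_0)$ and $P=c(1-c)$. We parametrize the two sides of $z=c$ by $r\in[0,1]$.

* **Inner side:** $z=c(1-r)$, with $(\theta,k)=(s,1/k_0)$ and ground state $f_+$.
* **Outer side:** $z=c+(1-c)r$, with $(\theta,k)=(-s,k_0)$ and ground state $f_-$.

On both sides $z(1-z)=Pp(r)$. Define $E(z)=(c-z)^sf_+(r)$ on $[0,c]$ and $F(z)=f_-(r)$ on $[c,1]$. Set
$$Q=z(1-z)(c-z),\qquad \omega=(z(1-z))^{a-1}|z-c|^{-s},\qquad \mathcal H=\omega^{-1}\partial_z(Q\omega\,\partial_z).$$
On the outer side $\mathcal H=-c\,\mathcal L_{-s,k_0}$, and on the inner side $\mathcal H=(1-c)\mathcal L_{-s,1/k_0}$. Using (1) and the identity $\mathcal L_{-s,k}(r^sf)=r^s(\mathcal L_{s,k}f+asp'f)$, we get
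$$\frac{\mathcal HE}{E}=s\big[A_-(z-c)-cM_++a(2c-1)\big],\qquad \frac{\mathcal HF}{F}=s\big[A_-(z-c)-(1-c)M_-\big]. \tag{3}$$
Because $\Delta(k_0)=0$, the two right sides are the same affine function.

On the hemisphere $S_+=\{|X|=1,\ t>0\}$ use Lamé's sphero-conal coordinates $0\le\lambda_1\le c\le\lambda_2\le1$:
$$|x|^2=\frac{\lambda_1\lambda_2}{c},\qquad |y|^2=\frac{(1-\lambda_1)(1-\lambda_2)}{1-c},\qquad t^2=\frac{(c-\lambda_1)(\lambda_2-c)}{P}.$$
Define $U=E(\lambda_1)F(\lambda_2)$ on $\overline{S_+}$ and extend it $s$-homogeneously.

The $\lambda_i$ are the roots of a quadratic with smooth coefficients, and they are distinct for $t>0$. So $U$ is continuous, and it is smooth for $t>0$. Its trace $u(z)$ on the equator is $E$ for $z<c$ and $0$ for $z\ge c$.

**Monotonicity.** Let $r_+$ and $r_-$ be the parameters of $\lambda_1$ and $\lambda_2$. Then
$$t^2=r_+r_-,\qquad |x|^2=c(1-r_+)(1+k_0r_-),\qquad U=c^sr_+^sf_+(r_+)f_-(r_-).$$
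At fixed $t$, $|x|^2$ decreases in $r_+$. By Lemma 3(1), $r_+\,d\log U/dr_+\ge s-\frac s2-\frac s2=0$. Hence
$$U\text{ is nonincreasing in }z\text{ for fixed }|\xi|\text{ and }t. \tag{4}$$

**The equation.** Under $z$, the area measure of $S^{n-1}$ pushes forward to $C_0\,d\sigma$, where $d\sigma=(z(1-z))^{a-1}dz$ and $C_0>0$. Put $d\mu=C_0^{-1}c_st^{1-2s}dS$ on $S_+$. Let $\mathcal X$ be the space of invariant functions in $H^1(S_+,\mu)$. Functions smooth up to the boundary are dense in $\mathcal X$. Traces on the equator are written in lower case, as functions of $z$.

In the coordinates above,
$$d\mu=\tfrac{c_s}2P^{s-a}(\lambda_2-\lambda_1)\,\omega(\lambda_1)\omega(\lambda_2)\,d\lambda_1d\lambda_2,\qquad |\nabla W|^2=4\,\frac{Q(\lambda_1)W_{\lambda_1}^2-Q(\lambda_2)W_{\lambda_2}^2}{\lambda_2-\lambda_1}.$$
Since $Q\omega E'^2=O((c-z)^{s-1})$, we have $U\in\mathcal X$.

Now integrate by parts in each variable. The flux $Q\omega F'$ vanishes at $c$ and at $1$. The flux $Q\omega E'$ vanishes at $0$ and tends to $-sP^a$ at $c$. With (3) and $4A_-=n-s$ we obtain, for smooth $W\in\mathcal X$,
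$$\int\big(\nabla U\cdot\nabla W-s(n-s)UW\big)d\mu=-\int_c^1gw\,d\sigma,\qquad g=\frac{\Gamma(1+s)}{\Gamma(1-s)}\,\frac{P^sF(z)}{(z-c)^{s}} . \tag{5}$$

## 4. The energy on a hemisphere

Put $d\nu=z^{a-1+s}(1-z)^{a-1-s}dz$ and
$$\|W\|^2=\int\big(|\nabla W|^2+4a(a-s)W^2\big)d\mu,$$
$$Kh(z)=\frac{(1-z)^{1-a}}{\Gamma(s)}\int_z^1(z'-z)^{s-1}(1-z')^{a-1-s}h(z')\,dz' .$$
By Tonelli's theorem, $K:L^1(\nu)\to L^1(\sigma)$ is bounded. If $Kh=0$ a.e. on $(\zeta,1)$, then $h=0$ a.e. there, by Abel inversion. In particular $K$ is injective.

The next lemma rests on Bateman's fractional integral of Jacobi polynomials [AF]. Abel transforms of this kind are a classical tool in mixed boundary value problems [Sn].

**Lemma 5.** *For each $W\in\mathcal X$ there is a unique $Tw\in L^2(\nu)$ with $w=K(Tw)$, and $\int(Tw)^2d\nu\le\|W\|^2$.*

*Proof.* The polynomials ${}_2F_1(-j,j+2a-1;b;1-z)$ are orthogonal for the weight $z^{2a-b-1}(1-z)^{b-1}$. Their squared norms are
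$$\frac{j!\,\Gamma(b)^2\,\Gamma(j+2a-b)}{(2j+2a-1)\,\Gamma(j+2a-1)\,\Gamma(j+b)} .$$
Let $\pi_j$ and $\pi_j^*$ be the normalized polynomials for $b=a$ and $b=a-s$. They form orthonormal bases of $L^2(\sigma)$ and $L^2(\nu)$. From $K(1-z)^i=\frac{\Gamma(i+a-s)}{\Gamma(i+a)}(1-z)^i$ we get
$$K\pi_j^*=\beta_j^{-1/2}\pi_j,\qquad \beta_j=\frac{\Gamma(j+a+s)}{\Gamma(j+a-s)} .$$

The polynomial $|\xi|^{2j}\pi_j(z)$ is harmonic. By separation of variables,
$$W_j=C_j\,|\xi|^{2j}\pi_j(z)\,{}_2F_1(j+a,\,j+a-s;\,2j+2a;\,1-t^2)$$
solves the Euler–Lagrange equation of $\|\cdot\|^2$ on $S_+$. Gauss's connection formula gives, for suitable $C_j$,
$$W_j=\pi_j(z)\Big(1-\frac{\beta_j}{2sc_s}t^{2s}+O(t^2)\Big),$$
and this expansion can be differentiated in $t$.

Green's formula then gives $\langle W,W_j\rangle=\beta_jw_j$, where $w_j=\int w\pi_j\,d\sigma$. So the functions $\beta_j^{-1/2}W_j$ are orthonormal, and Bessel's inequality gives $\sum\beta_jw_j^2\le\|W\|^2$. Take $Tw=\sum\beta_j^{1/2}w_j\pi_j^*$. ∎

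Define $\Phi=Tu$ on $(0,c)$, and
$$\Phi(z)=\frac{z^{1-a-s}}{\Gamma(s)}\int_c^z(z-z')^{s-1}z'^{\,a-1}g(z')\,dz'\quad\text{on }(c,1).$$
This last function is bounded. By Fubini's theorem,
$$\int_c^1gw\,d\sigma=\int_c^1\Phi\,Tw\,d\nu. \tag{6}$$
In particular (5) extends by density to all of $\mathcal X$. Also $Tu=\Phi\mathbf 1_{(0,c)}$. Set
$$\Theta=\Big(\frac z{1-z}\Big)^s\Phi^2,\qquad \kappa=\Gamma(1+s)^2P^s .$$
Then $\Phi^2d\nu=\Theta\,d\sigma$. We use this value of $\kappa$ in $J$.

**Lemma 6.** *Let $V\in\mathcal X$ and $W=V-U$. Suppose $v>0$ a.e. on $(0,\zeta)$ and $v=0$ a.e. on $(\zeta,1)$, for some $\zeta\in[0,1]$. Then*
$$\mathcal E(V):=\|W\|^2-2\int_c^1gw\,d\sigma+\kappa\big(\sigma\{v>0\}-\sigma\{u>0\}\big)\ \ge\ \int_c^\zeta(\kappa-\Theta)\,d\sigma .$$

*Proof.* By Lemma 5 and (6), the first two terms add up to at least
$$\int_0^1\big(Tw-\Phi\mathbf 1_{(c,1)}\big)^2d\nu-\int_c^1\Phi^2d\nu=\int_0^1(Tv-\Phi)^2d\nu-\int_c^1\Phi^2d\nu .$$
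Since $Tv=0$ on $(\zeta,1)$, this is at least $-\int_c^\zeta\Theta\,d\sigma$. ∎

The following integral constraint is proved in Section 6.

**Proposition 7.** *For every $\zeta\in[0,1]$, the oriented integral $\int_c^\zeta(\kappa-\Theta)\,d\sigma$ is nonnegative.*

## 5. Proof of Theorem 1

Every ball lies in a ball $B$ centred at the origin, so it suffices to treat such $B$. We extend competitors by $U$ outside $B$.

**Step 1: extremal minimizers.** By the direct method, the set of minimizers is nonempty and compact in $L^2(t^{1-2s})$. It is closed under maxima and minima, because
$$J(V\vee V')+J(V\wedge V')=J(V)+J(V').$$
Maximizing and minimizing $\int_{B\cap\{t>0\}}t^{1-2s}V$ over this set therefore gives a greatest and a least minimizer. Both are invariant. Let $V$ be either one. It suffices to show that $V=U$.

**Step 2: polarization** (compare [BS]). Let $\tau$ exchange the coordinates $x_1$ and $y_1$, and let
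$$D=\{|x_1|<|y_1|\}=\{z<z\circ\tau\}.$$
By invariance, $V-V\circ\tau$ is odd across both hyperplanes $x_1=\pm y_1$, so its trace on them is zero. Hence
$$V^*=\begin{cases}V\vee(V\circ\tau)&\text{in }D,\\ V\wedge(V\circ\tau)&\text{outside }D\end{cases}$$
lies in the weighted space $H^1$.

At each point, $V^*$ and $V^*\circ\tau$ take the same two values as $V$ and $V\circ\tau$. So $J(V^*)=J(V)$. By (4), $V^*=U$ outside $B$. Thus $V^*$ is a minimizer.

If $V$ is the greatest minimizer, it follows that $V\ge V\circ\tau$ in $D$. If $V$ is the least, it follows that $V\le V\circ\tau$ outside $D$, which is the same statement. This inequality passes to the trace on $\{t=0\}$.

On $S^{n-1}$ the pair $(z,z\circ\tau)$ has a positive density on $(0,1)^2$. So on almost every sphere the trace of $V$ agrees a.e. with a nonincreasing function of $z$. Define $V_R(X)=R^{-s}V(RX)$ for $X\in S_+$. Then Lemma 6 applies to $V_R$ for a.e. $R$, and Proposition 7 gives $\mathcal E(V_R)\ge0$.

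**Step 3: the null Lagrangian.** Write $W=V_R-U$ and $\dot W=R\,\partial_RW$. In polar coordinates, the difference between the bulk energies of $V$ and $U$ is
$$C_0\int_0^\infty R^{n-1}\!\int\Big[2sU(\dot W+sW)+(\dot W+sW)^2+2\nabla U\cdot\nabla W+|\nabla W|^2\Big]d\mu\,dR ,$$
where the gradients are tangential. Subtract from the bracket the null Lagrangian
$$R^{1-n}\,\partial_R\Big(R^n\big[2sUW-(2a-s)W^2\big]\Big).$$
Its integral is zero. Indeed, $W=0$ for large $R$. Also Hardy's inequality gives $\int R^{n-1}\int W^2d\mu\,dR<\infty$, so the boundary term tends to zero along some sequence $R\to0$.

What remains of the bracket is
$$(\dot W+2aW)^2+(2a-s)^2W^2+|\nabla W|^2+2\big(\nabla U\cdot\nabla W-s(n-s)UW\big).$$
Since $(2a-s)^2=4a(a-s)+s^2$, formula (5) yields
$$J(V)-J(U)=C_0\int_0^\infty R^{n-1}\Big\{\int\big[(\dot W+2aW)^2+s^2W^2\big]d\mu+\mathcal E(V_R)\Big\}dR .$$
The left side is nonpositive, and every term on the right is nonnegative. Hence $W=0$. ∎

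## 6. Proof of Proposition 7

### 6.1. Formulas for $\Theta$

On either side put
$$\eta=kr,\qquad \varepsilon=\frac{\eta}{1+\eta},\qquad \varphi=(1+kr)^{a-1}f .$$
Note that $r$ is an increasing convex function of $\varepsilon$. Define
$$\mathcal A\varphi(r)=\begin{cases}\varphi(r)+s\,\mathbb E\,\dfrac{\varphi(r)-\varphi(r-rY)}{Y},\quad Y\sim\mathrm{Beta}(1-s,1+s)&\text{(inner side)},\\[2mm] \mathbb E\,\varphi(r-rY),\quad Y\sim\mathrm{Beta}(s,1-s)&\text{(outer side)},\end{cases}$$
and let $I=\mathcal A\varphi/(1+kr)^{a-1}$.

On the outer side, the definition of $\Phi$ reads $\Phi=\Gamma(1+s)P^sz^{-s}I$.

On the inner side $\mathcal Ar^i=\frac{(1+s)_i}{i!}r^i$, where $(\cdot)_i$ is the rising factorial. Hence
$$s\int_0^r(r-r')^{s-1}\mathcal A\varphi(r')\,dr'=r^s\varphi(r)$$
for polynomials, and by approximation for all $\varphi\in C^1[0,1]$. Solving $K(Tu)=u$ with this identity gives $\Phi=\Gamma(1+s)(1-z)^sI$.

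So on both sides $\Theta/\kappa=p^\theta I^2$. On each side $d\sigma$ is a constant multiple of $p^{a-1}dr$. We must therefore prove
$$\theta\int_0^{r_0}(\Theta/\kappa-1)\,p^{a-1}dr\ge0\qquad\text{for all }r_0\in[0,1]. \tag{7}$$
It suffices to find a lower bound $\psi\le\operatorname{sgn}(\theta)(\Theta/\kappa-1)$ with the following property:

**(∗)** $\psi$ is nonnegative on an initial interval and nonpositive afterwards, and $\int_0^1\psi\,p^{a-1}dr\ge0$.

We use the identity $(1+kr(1-Y))/(1+kr)=1-\varepsilon Y$. On the outer side, Lemma 3(2) gives $f\le1+s\alpha kr$. Therefore
$$0<I\le\mathbb E(1-\varepsilon Y)^{a-1}+sM_-\eta,\qquad\text{where }\mathbb EY^i=\frac{(s)_i}{i!}. \tag{8}$$
On the inner side, suppose $\bar\alpha\ge M_+/(1+s)$ and $j:=a-1-s\bar\alpha>0$. Lemma 3(2) gives $f\ge(1-\varepsilon)^{s\bar\alpha}$ and $\varphi(r-rY)\le(1-\varepsilon Y)^j\varphi(r)$. Therefore
$$I\ge(1-\varepsilon)^{s\bar\alpha}\Big(1+s\,\mathbb E\,\frac{1-(1-\varepsilon Y)^j}{Y}\Big),\qquad\text{where }\mathbb EY^i=\frac{(1-s)_i}{(i+1)!}. \tag{9}$$

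### 6.2. Dimension 16, outer side

Here $\frac12\le k\le1$. We have $\varepsilon(1-\varepsilon)(3-\varepsilon)\le\frac23$, as one sees by treating $\varepsilon\le\frac13$ and $\varepsilon\ge\frac13$ separately. So
$$\mathbb E(1-\varepsilon Y)^3\le1-s\big(3\varepsilon-\tfrac32\varepsilon^2+\tfrac13\varepsilon^3\big)+\tfrac{s^2}{2}\varepsilon^2(3-\varepsilon),\qquad \tfrac12\varepsilon^2(3-\varepsilon)\le\tfrac\eta3 .$$
By (8) and Lemma 4, $I\le1-sH\le e^{-sH}$, where
$$H(\eta)=3\varepsilon-\tfrac32\varepsilon^2+\tfrac13\varepsilon^3-\tfrac{35}{32}\eta .$$
Thus $\Theta/\kappa\le(G(\eta)/(1-r))^s$ with $G=e^{-2H}/(1+\eta)$. We claim that
$$G(\eta)\le q(r):=1-\tfrac32r+r^2. \tag{10}$$

*Case $\eta\le\frac38$.* Put $H_0=\frac32\eta-2\eta^2\in[0,\frac9{32}]$. Using $\frac{35}{32}<1.1$,
$$(1+\eta)^2(H-H_0)\ge\eta\,\big[2\eta(\eta-0.3)^2+2.6\eta^2-1.88\eta+0.4\big]\ge0 .$$
By convexity and $e^{-9/16}<\frac{37}{64}$, we have $e^{-2H_0}\le1-\frac32H_0$. Also
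$$(1+\eta)q(2\eta)-\big(1-\tfrac32H_0\big)=\tfrac\eta4(1-4\eta)^2\ge0 .$$
Hence $G(\eta)\le q(2\eta)$. Since $r\le2\eta\le\frac34$, we have $q(2\eta)\le q(r)$.

*Case $\frac38\le\eta\le1$.* The function $H$ is concave in $\eta$, so $\log G$ is convex. The first case gives $G(\frac38)\le\frac7{16}$. Also $G(1)=\frac12e^{-7/48}\le\frac{24}{55}<\frac7{16}$. So $G\le\frac7{16}=\min q$. This proves (10).

By (10) and Bernoulli's inequality,
$$1-\Theta/\kappa\ge\psi:=s\,\frac{r(\frac12-r)}{1-r}.$$
The function $\psi$ changes sign at $r=\frac12$, and $p^3/(1-r^2)^3$ is positive and nonincreasing. So (∗) follows from
$$\int_0^1\frac{r(\frac12-r)}{1-r}(1-r^2)^3dr=\frac1{12}-\frac4{105}-\frac1{24}=\frac1{280}>0 .$$

### 6.3. Dimension 16, inner side

Here $1\le k\le2$ and $\varepsilon\le\frac23$. By Lemma 4 we may take $\bar\alpha=4/(3+s)\in[1,\frac43]$. Then $j=3\bar\alpha-1$.

In (9) use $(1-\varepsilon Y)^j\le(1+j\varepsilon Y)^{-1}$, together with
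$$1+s\,\mathbb E\frac{\delta}{1+\delta Y}=(1+\delta)^s\qquad(\delta\ge0).$$
This identity follows from the moments of $Y$ and analytic continuation. We obtain
$$\tfrac1s\log(\Theta/\kappa)\ge\log(1-r)+L_{\bar\alpha}(\varepsilon),\qquad L_{\bar\alpha}=(2\bar\alpha-1)\log(1-\varepsilon)+2\log\big(1+(3\bar\alpha-1)\varepsilon\big).$$

We claim that $L_{\bar\alpha}\ge L:=3\varepsilon-\frac92\varepsilon^2+\varepsilon^3$ on $[0,\frac23]$. Both sides vanish at $\varepsilon=0$. By concavity in $\bar\alpha$, it suffices to check $\bar\alpha=1$ and $\bar\alpha=\frac43$. We compute
$$(L_1-L)'=\frac{3\varepsilon^2(4-7\varepsilon+2\varepsilon^2)}{(1-\varepsilon)(1+2\varepsilon)}\ge0,\qquad (L_{4/3}-L)'=\frac{\frac43-8\varepsilon+24\varepsilon^2-33\varepsilon^3+9\varepsilon^4}{(1-\varepsilon)(1+3\varepsilon)} .$$
The last numerator is decreasing, since its derivative is at most $-8+48\varepsilon-75\varepsilon^2<0$. So $L_{4/3}-L$ attains its minimum at an endpoint. At $\varepsilon=\frac23$ it equals $\frac13\log3-\frac8{27}>0$. This proves the claim.

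Consequently
$$\Theta/\kappa-1\ge\psi:=s\,[L(\varepsilon)+\log(1-r)].$$
As a function of $\varepsilon$, $\psi$ is concave and vanishes at $0$. So it has the sign pattern in (∗).

For the integral, note that $(1+\eta)^3L=3\eta+\frac32\eta^2-\frac12\eta^3$. For $i=0,1,2,3$,
$$4\!\int_0^1\! r^i(1-r)^3dr=1,\ \tfrac15,\ \tfrac1{15},\ \tfrac1{35},\qquad -4\!\int_0^1\! r^i(1-r)^3\log(1-r)\,dr=\tfrac14,\ \tfrac9{100},\ \tfrac{37}{900},\ \tfrac{319}{14700}.$$
Therefore
$$\frac4s\int_0^1\psi\,p^3dr=-\frac14+\frac{33}{100}k-\frac7{300}k^2-\frac{529}{14700}k^3 .$$
This is concave in $k$ and exceeds $\frac1{50}$ at $k=1$ and at $k=2$. So (∗) holds.

### 6.4. Dimension 12, $s=1/2$, outer side

Here $\frac23\le k\le\frac45$. So $\varepsilon\le\frac49$ and $\eta\le\varepsilon+\frac95\varepsilon^2$. By (8) and Lemma 4,
$$I\le1-\varepsilon+\tfrac38\varepsilon^2+\tfrac5{16}\eta\le1-\tfrac{11}{16}\varepsilon+\tfrac{15}{16}\varepsilon^2 .$$
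Since $(1-\varepsilon)^{1/4}\le1-\varepsilon/4$, we get $(1-\varepsilon)^{1/4}I\le1-\delta$, where $\delta=\frac{15}{16}\varepsilon-\frac{10}9\varepsilon^2\in[0,\frac15]$. Using $(1-\delta)^2\le1-\frac95\delta$,
$$1-\Theta/\kappa\ge\psi:=1-(1-r)^{-1/2}\big(1-\tfrac53\varepsilon+2\varepsilon^2\big).$$
The sign of $\psi$ is that of $1-r-(1-\frac53\varepsilon+2\varepsilon^2)^2$. This function is concave in $\varepsilon$ and vanishes at $0$, which gives the sign pattern. Finally,
$$\int_0^1\psi\,p^2dr=\int_0^1\Big[p^2-(1-r)^{3/2}\big(1+\tfrac13\eta+\tfrac43\eta^2\big)\Big]dr=-\frac1{15}+\frac9{70}k-\frac{13}{378}k^2 .$$
This increases on $[\frac23,\frac45]$ and exceeds $0.003$ at $k=\frac23$. So (∗) holds.

### 6.5. Dimension 12, $s=1/2$, inner side

Here $\frac54\le k\le\frac32$ and $\varepsilon\le\frac35$. Take $\bar\alpha=\frac{13}{15}$, so that $j=\frac{47}{30}$. Convexity in $j\in[1,2]$ gives $(1-\delta)^j\le1-j\delta+(j-1)\delta^2$ for $0\le\delta\le1$. Since $\mathbb EY=\frac14$, (9) yields
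$$\Theta/\kappa\ge(1-r)^{1/2}(1-\varepsilon)^{11/30}\big(1+\tfrac{47}{60}\varepsilon-\tfrac{17}{240}\varepsilon^2\big)^2 .$$

On $[0,\frac35]$ the square is at least $1+\frac{47}{30}\varepsilon+\frac25\varepsilon^2$. Also
$$(1-\varepsilon)^{11/30}\ge1-\tfrac{11}{30}\varepsilon-\tfrac15\varepsilon^2 .$$
All nonconstant Taylor coefficients of the left side are negative, so it suffices to check this at $\varepsilon=\frac35$. There $0.4^{11/30}>0.71>0.708$.

The product of these two lower bounds is
$$1+\tfrac65\varepsilon-\tfrac{337}{900}\varepsilon^2-\tfrac{23}{50}\varepsilon^3-\tfrac2{25}\varepsilon^4\ \ge\ 1+\tfrac65\varepsilon-\tfrac7{10}\varepsilon^2 .$$
Hence
$$\Theta/\kappa-1\ge\psi:=(1-r)^{1/2}\big(1+\tfrac65\varepsilon-\tfrac7{10}\varepsilon^2\big)-1 .$$
The function $\log(1+\psi)$ is concave in $\varepsilon$ and vanishes at $0$, which gives the sign pattern. Finally,
$$\int_0^1\psi\,p^2dr=\int_0^1\Big[(1-r)^{5/2}\big(1+\tfrac{16}5\eta+\tfrac32\eta^2\big)-p^2\Big]dr=-\frac1{21}+\frac{23}{630}k+\frac{k^2}{770}.$$
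This increases in $k$ and equals $\frac1{22176}>0$ at $k=\frac54$. So (∗) holds.

This proves (7) in all four cases, and with it Proposition 7 and Theorem 1. ∎

## References

[ABD] G. Alberti, G. Bouchitté, G. Dal Maso, *The calibration method for the Mumford–Shah functional and free-discontinuity problems*, Calc. Var. PDE 16 (2003).

[AF] R. Askey, J. Fitch, *Integral representations for Jacobi polynomials and some applications*, J. Math. Anal. Appl. 26 (1969).

[BS] F. Brock, A. Yu. Solynin, *An approach to symmetrization via polarization*, Trans. Amer. Math. Soc. 352 (2000).

[CRS] L. Caffarelli, J.-M. Roquejoffre, Y. Sire, *Variational problems with free boundaries for the fractional Laplacian*, J. Eur. Math. Soc. 12 (2010).

[DJ] D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).

[DR] D. De Silva, J.-M. Roquejoffre, *Regularity in a one-phase free boundary problem for the fractional Laplacian*, Ann. Inst. H. Poincaré Anal. Non Linéaire 29 (2012).

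[DS] D. De Silva, O. Savin, *Regularity of Lipschitz free boundaries for the thin one-phase problem*, J. Eur. Math. Soc. 17 (2015).

[DSS] D. De Silva, O. Savin, Y. Sire, *A one-phase problem for the fractional Laplacian: regularity of flat free boundaries*, Bull. Inst. Math. Acad. Sin. 9 (2014).

[EKPSS] M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, *Minimizers for the thin one-phase free boundary problem*, Comm. Pure Appl. Math. 74 (2021).

[FR] X. Fernández-Real, X. Ros-Oton, *Stable cones in the thin one-phase problem*, Amer. J. Math. 146 (2024); arXiv:2009.11626.

[FTW] B. Firester, R. Tsiamis, Y. Wang, *Area-minimizing capillary cones*, arXiv:2601.18794.

[NP] M. Novaga, E. Paolini, *Fractional minimality of the Simons cone for $s$ close to 1*, arXiv:2611.32338.

[P] G. Palatucci, *A singular Lawson cone minimizing the fractional perimeter in dimension seven*, arXiv:2611.33496.

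[S] *Minimality of the Simons cone and entire minimal graphs for the fractional perimeter*, arXiv:2612.00928.

[Sn] I. N. Sneddon, *Mixed Boundary Value Problems in Potential Theory*, North-Holland, 1966.
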